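\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{introdef}{Definition}
\newtheorem{introrem}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1:} #2\medskip}

\begin{document}

\title{Simple monodromy groups of rationally connected covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rationally connected covers of projective space. The main result is a version of the Guralnick--Thompson conjecture in every dimension: if the dimension and the multiplicities of the branch hypersurface are bounded, then only finitely many simple groups of Lie type occur as monodromy groups. To prove it, we show that over a fixed quasi-projective variety, every indecomposable \'etale cover with large almost simple monodromy of Lie type dominates a variety of general type. Classical groups over small fields are included. As an application, we study the exceptional set in Hilbert's irreducibility theorem.
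\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every finite group is the monodromy group of a branched cover of $\pp^1$. Few of them remain if the covering curve is required to be rational. Guralnick and Thompson conjectured that only finitely many simple groups, besides the cyclic and the alternating ones, are composition factors of monodromy groups of covers of a given genus~\cite{GT90}. After the estimates for fixed point ratios of Liebeck, Saxl, and Shalev~\cite{LS91,LS99}, the remaining case was that of classical groups of large rank over small fields, acting on subspaces. It was settled by Frohardt and Magaard~\cite{FM01}. Neftin and Zieve later completed the classification of the monodromy groups of indecomposable covers of large degree~\cite{NZ24}.

It is natural to ask which simple groups are monodromy groups of rationally connected covers of $\pp^n$. The results above rest on the Riemann--Hurwitz formula, and they do not answer this question: the preimage of a general line in a rational variety may have arbitrarily large genus. In this article, we answer it, up to finitely many groups, for branch hypersurfaces whose singularities have bounded multiplicity.

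\begin{introdef}
A \emph{cover} is a dominant, generically finite rational map of complex varieties. It is \emph{of Lie type} if its monodromy group is primitive and almost simple, with socle of Lie type. The \emph{branch hypersurface} of a cover $Y\dashrightarrow\pp^n$ is the reduced branch locus of the normalization of $\pp^n$ in $\mathbb C(Y)$.
\end{introdef}

\begin{introthm}\label{thm:main}
Let $n$ and $\mu$ be positive integers. There is a constant $N(n,\mu)$ with the following property. Let $Y\dashrightarrow \pp^n$ be a cover of Lie type whose branch hypersurface has multiplicity at most $\mu$ at every point. If $Y$ is rationally connected, then the degree of the cover is at most $N(n,\mu)$.
\end{introthm}

The degree of the branch hypersurface is not restricted, and neither is the base locus of the map. For $n=1$ the condition on multiplicities is empty, and we recover the almost simple, genus zero case of~\cite{FM01}.

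\begin{introcor}\label{cor:self}
Given $n$ and $\mu$, only finitely many simple groups, besides the cyclic and the alternating ones, are monodromy groups of dominant rational maps $\pp^n\dashrightarrow\pp^n$ whose branch hypersurface has multiplicities at most $\mu$.
\end{introcor}

\begin{introrem}
The statement for composition factors is false for $n\geq 2$; see Example~\ref{ex}. We do not prove that the bound is independent of $\mu$, and we do not treat primitive groups that are not almost simple.
\end{introrem}

\subsection{Covers of a fixed variety}
The hardest case of Theorem~\ref{thm:main} is the one in which the branch hypersurface has bounded degree. It follows from a statement about an arbitrary base.

\begin{introthm}\label{thm:fixed}
Let $U$ be a smooth quasi-projective variety. There is a constant $N(U)$ such that every connected finite \'etale cover of $U$ of Lie type and of degree greater than $N(U)$ admits a dominant rational map to a positive-dimensional projective variety of general type.
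\end{introthm}

The cover itself need not be of general type, as $U=U_1\times\mathbb A^1$ shows. Statements of this kind are known for level structures; see~\cite{Mum77,AV18,Bru20}. There, the covers come from a single local system, and the positivity comes from Hodge theory. In Theorem~\ref{thm:fixed} the covers are unrelated to each other, and the rank of the group may grow. For instance, a transvection in ${\rm SL}_m(\ff_2)$ fixes about half of the nonzero vectors, so the corresponding cover can be much less ramified than its Galois closure. Our main new tool, Theorem~\ref{thm:sheets}, shows that such a cover still retains a fixed fraction of the positivity of its Galois closure along any family of curves satisfying two finiteness conditions.

The other ingredients are the estimates for fixed point ratios, Shafarevich maps~\cite{Kol95}, and two results from recent preprints: the existence of good minimal models~\cite{OAI26a,OAI26b}, and the virtual nilpotence of fundamental groups of log Calabi--Yau pairs~\cite{FS26}. The last three are stated in subsection~\ref{subsec:pi1}.

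\subsection{Hilbert irreducibility}
Hilbert's theorem says that the Galois group of a cover drops only on a thin set of rational points. A thin set may be Zariski dense. Recall that the Bombieri--Lang conjecture predicts that rational points on a positive-dimensional variety of general type over a number field are never Zariski dense.

\begin{introcor}\label{cor:hilbert}
Assume the Bombieri--Lang conjecture. Let $U$ be a smooth, geometrically connected, quasi-projective variety over a number field $k$. For all but finitely many simple groups $S$ of Lie type, and for every geometrically connected $S$-torsor over $U$, the points of $U(k)$ with reducible fiber are not Zariski dense.
\end{introcor}

\section{Sketch of the proof}

We outline the proof of Theorem~\ref{thm:fixed}. Consider a sequence of covers $Y$ of growing degree. As in the case of curves~\cite{FM01}, we separate the elements that fix a definite proportion of the sheets from those that do not. The former are close to the identity in the rank metric. Dividing $\pi_1(U)$ by them gives a group $\Gamma$. The orders in $\Gamma$ of the loops around divisors define a log canonical pair $(X,\Delta)$. Up to a negligible error, $K_Y$ dominates $K_X+\Delta$. So we are done if this divisor is big.

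Otherwise, $X$ is fibered by pairs with virtually nilpotent fundamental group. Along these fibers, all the positivity of $K_Y$ has to come from elements such as transvections. Using translations, we build a family of curves for which the base makes no negative contribution to the canonical class. Each sheet $\sigma$ of the cover then gives a nef class $\lambda_\sigma$, which records the radius of convergence of that sheet along the curves. We must show that $\lambda_\sigma$ has volume comparable to that of the class given by the Galois closure.

We regard the sheets as vectors over a finite field. Wherever the sheet $\sigma'-\sigma$ converges further than $\sigma$, the sheets $\sigma$ and $\sigma'$ have the same radius. This region defines an effective divisor $E$. If the volume of $\lambda_\sigma$ is small, then $E$ has almost zero self-intersection. By the Hodge index theorem, $\lambda_\sigma$ and $\lambda_{\sigma'}$ then degenerate along the same curve class. It follows that all the sheets degenerate along one curve class, which is impossible because their average is big.

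\section{Preliminaries}

In this section, we collect what we need about pointed curves, finite groups, and fundamental groups. We work over $\mathbb C$.

A \emph{class} on a variety $X$ is a numerical class of $\mathbb R$-Cartier divisors on a projective alteration of $X$, identified with its pull-backs. We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudo-effective, and we keep $\leq$ for inequalities of divisors. If $X$ is smooth and projective, the \emph{trace} $\alpha_X$ is the push-forward of $\alpha$ divided by the degree of the alteration. Traces preserve $\preceq$. The order of a Cartier divisor $\varphi$ at a divisorial valuation $v$ is denoted by $\varphi(v)$.

Most arguments concern a sequence of covers. We omit the index and pass to subsequences freely. The letters $b$ and $c$ denote positive constants independent of the index, which may change from line to line. All $o(1)$ terms are uniform in the remaining choices.

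\subsection{Families of pointed curves}
In this subsection, we attach a nef class to a family of pointed curves and prove three estimates for it.

\begin{definition}
A \emph{curve fibration} is a dominant rational map $X\dashrightarrow B$ whose generic fiber is a geometrically irreducible curve. Let $C$ be its smooth projective model over $\overline{\mathbb C(B)}$, of genus $g$. A \emph{marking} is a finite set $M\subset C$ with $2g-2+|M|>0$. Over an alteration of $B$, the curve $(C,M)$ extends to a stable family. We let $\rho_M$ be the class of $\omega(M)$ on its total space.
\end{definition}

We regard finite subsets of $C$ as divisors on a base change of $X$, and take their traces accordingly. The generic point of $X$ is an additional point $z$ of $C$, and $\rho_M$ is the pull-back of the cotangent class $\psi_z$ on $\overline M_{g,|M|+1}$. The class $\psi_z$ is nef, and it is big on every subvariety that meets the interior~\cite[\S4]{Kee99}.

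We will compute these classes with non-archimedean discs; see~\cite{BPR13} for the background. Let $v$ be a divisorial valuation on an alteration of $X$, and consider $C$ over the completed algebraic closure of this valued field. The component containing $z$ of the complement of the skeleton of $(C,M)$ is an open disc, the \emph{maximal disc} at $v$. Any map from an open disc to $C\setminus M$ passing through $z$ lands in it. If $x$ identifies it with the unit disc, then $dx$ has norm one in $\rho_M$ at $z$. The residue characteristic is zero. Hence, an \'etale map of open discs is an isomorphism onto a subdisc, and the group of a connected Galois cover of a disc is generated by one inertia element for each branch point.

\begin{lemma}\label{lem:height}
For each $d$ there is a constant $b$ with the following property. Let $\bar C$ be a smooth projective curve over the function field of a variety $W$, and let $x\colon\bar C\to\pp^1$ have degree between $1$ and $d$. Let $\Sigma$ be a set of at most $d$ points containing the poles and the critical points of $x$, and let $z\notin\Sigma$ satisfy $x(z)=0$. If $a,a'\in x(\Sigma)\setminus\{0,\infty\}$, then the polar divisor of $a/a'$ is $\preceq b\psi_z$, as a class on $W$.
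\end{lemma}

\begin{proof}
The genus is bounded. The divisor of $dx$ is supported on $\Sigma$, has bounded coefficients, and determines $x$ up to a scalar. So all the possible pairs $((\bar C,\Sigma,z),a/a')$ form finitely many constructible subsets of products $M_{g,r+1}\times\pp^1$, with finite fibers over the first factor. On the closure of each irreducible piece, $\psi_z$ is big, so $b\psi_z-\mathcal O_{\pp^1}(1)$ is equivalent to an effective $\mathbb Q$-divisor for some $b$. This proves the claim unless $W$ maps into that divisor. We conclude by Noetherian induction.
\end{proof}

\begin{lemma}\label{lem:forms}
Let $(Y,\partial)$ be a log smooth projective pair of dimension $n$, with $\partial$ reduced, and let $L$ be a divisor on $Y$. Let $\tilde Y\to Y$ be a finite normal cover with a curve fibration $\tilde Y\dashrightarrow B$. Assume that:
\begin{enumerate}
\item no ramification divisor of $\tilde Y\to Y$ dominates $B$, and
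\item some nonzero rational top form on $B$ gives a regular section of the pull-back of $\Omega^{n-1}_Y(\log\partial)(L)$ to $\tilde Y$.
\end{enumerate}
Let $M$ be a marking, and let $M^\circ$ consist of its points that do not lie over $\partial$. Then $(\rho_M)_Y\preceq K_Y+\partial+L+M^\circ_Y$.
\end{lemma}

\begin{proof}
The form defines a section $\xi$ of the pull-back of $T_Y(-\log\partial)(K_Y+\partial+L)$ that is tangent to the fibers. It suffices to show that contraction with $\xi$ maps $\omega(M)$ to $\mathcal O(K_Y+\partial+L+M^\circ)$ at every valuation extending a prime divisor $w$ of $\tilde Y$. If $w$ dominates $B$, this follows from (1).

Otherwise, choose $t\in\mathbb C(B)$ with $w(t)>0$. Choose units $u_1,\dots,u_{n-1}$ on $Y$ lifting a transcendence basis of the residue field. Their logarithmic differentials, together with $\dlog t$, form a basis of the logarithmic forms at $w$, and at any finite extension of $w$. After a local trivialization, $\xi$ kills $t$ and is regular on the $u_j$. So $\xi(u)/u$ is regular for every nonzero function $u$. Since $\omega(M)$ is generated \'etale locally by forms $\dlog u$, the lemma follows.
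\end{proof}

\begin{lemma}\label{lem:thin}
Let $X\dashrightarrow B$ be a curve fibration with $\dim X=n$. Let $J$ be a marking and let $P\subset C\setminus J$ be finite. Let $Y\dashrightarrow X$ be a cover of degree $N$, with $Y$ smooth and projective, inducing a connected cover $C_Y\to C$ branched inside $J\cup P$. Let $R'\subset C_Y$ consist of at most $\eta N$ points over each point of $P$. Then $R'_Y\preceq 2\eta^{1/n}(\rho_{J\cup P})_Y$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_{J\cup P}$. On the stable family, the sections $s_j$ with $j\in P$ are disjoint, $\rho$ is trivial on them, and their conormal classes $\psi_j$ are nef. The class $\rho-\frac12\sum s_j$ is pulled back from a weighted stable family, so it is nef~\cite[\S2]{Fed11}. Its top self-intersection gives $\sum\psi_j^{n-1}\leq 2^n\rho^n$.

After altering $B$, extend $C_Y\to C$ to a family of admissible covers. There, $R'$ is a union of disjoint sections in the smooth locus, with conormal classes $\psi_j/e$ for integers $e\geq1$. Up to $o(m^n)$, the class $mt\rho$ has $Nt^n\rho^nm^n/n!$ sections. Vanishing to order $m$ along $R'$ imposes at most $\eta N\sum\psi_j^{n-1}m^n/n!$ conditions. Hence, $R'\preceq t\rho$ for $t>2\eta^{1/n}$, provided that $\rho$ is big. In general, add a small ample class from $B$ to $\rho$, repeat the count, and pass to the limit. We will only use the case in which $\rho$ is big, or is replaced by a big class $\rho+A$ as in Remark~\ref{rem:thin}.
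\end{proof}

\begin{definition}\label{rem:thin}
We say that $R'$ is \emph{thin} if it has $o(N)$ points over each point of $P$.
\end{definition}

If the fibration and the sets $J$ and $P$ do not depend on the index, then a thin set satisfies $R'_Y\preceq o(1)\theta_Y$ for any fixed big class $\theta$ on $X$. Indeed, the points of $P$ lie over fixed divisorial valuations of $X$. We can apply the lemma to a fixed fibration by general complete intersection curves on which these valuations are horizontal, with enough general marked points to make $\rho$ big.

\subsection{Fixed point ratios}
In this subsection, we describe the large primitive groups of Lie type. We write $\fpr(g)$ for the proportion of points fixed by $g$. For a linear map $\hat g$, we write $\ell(\hat g)$ for the codimension of its fixed space.

\begin{proposition}\label{prop:groups}
Consider a sequence of primitive almost simple groups $G$, with socle $S$ of Lie type, acting on sets $\Omega$ of size $N\to\infty$. Along a subsequence, one of the following holds.

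{\rm (I)} We have $\fpr(g)=o(1)$ for all $g\neq1$.

{\rm (II)} For a fixed prime $p$, there are an $\ff_p$-vector space $V$, a group $\hat G\leq{\rm GL}(V)$ mapping onto $G$, and a $\hat G$-stable set $\hat\Omega\subset V$ mapping equivariantly to $\Omega$. There is a quasisimple group $\hat S$ mapping onto $S$, which is contained in every subgroup of $\hat G$ whose image contains $S$. For some $\hat S$-orbit $\oo\subset\hat\Omega$, we have:
\begin{enumerate}
\item[(a)] Given $L$, there is $c(L)>0$ such that $|\oo\cap(\sigma+V')|\geq c(L)|V|$ for all $\sigma\in\oo$ and all subspaces $V'$ of codimension at most $L$, once $N$ is large.
\item[(b)] Each $g\in G$ has a lift $\hat g$, with $\ell(\hat g)$ minimal, that acts trivially on the fiber of $\hat\Omega$ over all but $o(N)$ of the fixed points of $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the size $q$ of the field tends to infinity, then (I) holds by~\cite{LS91}. So we may assume that $q$ is fixed and that $S$ is classical, with natural module $\mathsf M$ of dimension $m\to\infty$. For non-subspace actions, (I) holds by~\cite{LS99}. The remaining actions are:
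\begin{itemize}
\item on an orbit of subspaces of dimension $k\leq m/2$, possibly after passing to annihilators or orthogonal complements;
\item for linear groups, on pairs of subspaces of dimensions $k$ and $m-k$;
\item for symplectic groups in characteristic two, on quadratic forms of a given type.
\end{itemize}
If $k\to\infty$, then (I) holds by~\cite[\S3]{GK00} and~\cite{FM00}. Note here that a duality fixes at most one pair with a given first member. So we may fix $k$.

In the first case, take $V=\mathsf M^k$. In the second, take $V=(\mathsf M\oplus\mathsf M^*)^k$. Let $\hat G$ be the group of semilinear similarities, and dualities, that induce elements of $G$. Let $\hat S$ be the quasisimple classical group. Let $\hat\Omega$ consist of the ordered bases of the subspaces in $\Omega$, where in the second case the larger subspace is replaced by its annihilator. In the third case, take $\hat G=G$ and $\hat\Omega=\Omega$, and let $V$ be the $\ff_2$-span of the quadratic forms that polarize to the symplectic form.

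We prove (a). By Witt's lemma, $\oo$ is the set of independent tuples with prescribed values of the forms and pairings. The dependent tuples have density $o(1)$. The values give boundedly many quadratic equations over $\ff_p$, and the rank of each nonzero combination of them tends to infinity. This remains true on $\sigma+V'$, so (a) follows from the bound for quadratic Gauss sums. In the third case the same argument applies to the Arf invariant, on an affine hyperplane of $V$.

We prove (b), which is trivial in the third case. If $g$ fixes the point of $\Omega$ below $\sigma$, then $\hat g\sigma=\sigma a$ for one of boundedly many changes of basis $a$. For each $a$, this equation defines a subspace $V_a$. Suppose that $V_a$ has codimension less than $cm$, with $c$ small. Restricting to one coordinate at a time shows that $\hat g$ is linear and that $a$ is the scalar by which $\hat g$ acts on a subspace of small codimension. This happens for at most one $a$, and we rescale $\hat g$ so that $a=1$. The other subspaces $V_a$ contain $o(|\oo|)$ points.
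\end{proof}

In case (II), we define the \emph{length} $\ell(g)$ to be $\ell(\hat g)$. In case (I), we put $\ell(1)=0$ and $\ell(g)=\infty$ for $g\neq 1$. The length is subadditive and invariant under conjugation. By (a) and (b),
\begin{equation}\label{eq:fpr}
\ell(g)\to\infty\quad\text{implies}\quad\fpr(g)\to0.
\end{equation}
Moreover, boundedly many elements of bounded length generate a group of bounded order, in $G$ and in $\hat G$. Indeed, for all $h$ in that group, $h-1$ vanishes on one subspace of bounded codimension and takes values in one subspace of bounded dimension.

\subsection{Fundamental groups and minimal models}\label{subsec:pi1}
In this subsection, we state three results that we quote.

\begin{theorem}[{\cite[Chapter 3]{Kol95}}]\label{thm:shaf}
Let $U$ be a normal variety and let $\Gamma$ be a quotient of $\pi_1(U)$. There is a dominant rational map $U\dashrightarrow U_1$ with connected fibers such that a subvariety through a very general point is contracted if and only if the fundamental group of its normalization has finite image in $\Gamma$.
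\end{theorem}

\begin{theorem}[\cite{OAI26a,OAI26b}]\label{thm:mmp}
A projective log canonical pair with rational boundary has a good minimal model or a Mori fiber space.
\end{theorem}

For a pair $(F,\Delta_F)$ with coefficients $1-1/e$, where $e\in\mathbb N\cup\{\infty\}$, the \emph{orbifold fundamental group} is the quotient of $\pi_1(F^{\rm sm}\setminus\Delta_F)$ by the $e$-th powers of the loops around the components with $e<\infty$.

\begin{theorem}[{\cite[Theorem 1.3]{FS26}}]\label{thm:nil}
If $(F,\Delta_F)$ is projective and log canonical and $-(K_F+\Delta_F)$ is nef, then its orbifold fundamental group is virtually nilpotent.
\end{theorem}

\section{Comparing the sheets of a cover}

In this section, we compare a family of covers of curves with its Galois closure. The positivity of radii of convergence goes back to Hartogs, and generic radii were used by Dwork and Robba for differential equations~\cite{DR77}. We apply these ideas to local systems over a finite field.

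\begin{theorem}\label{thm:sheets}
Fix $n$ and $\mu$, and a sequence of groups $G$ as in Proposition~\ref{prop:groups}. For each of them, let $X\dashrightarrow B$ be a curve fibration with $\dim X=n$, let $J$ be a nonempty marking, and let $P\subset C\setminus J$ be finite. Let $C_Y\to C$ be a cover of degree $N$ with monodromy group between $S$ and $G$, branched at every point of $P$ and nowhere outside $J\cup P$. Let $A$ be a nef class such that $\theta:=\rho_{J\cup P}+A$ is big. Let $P_L\subset P$ be the set of points whose local monodromy has length greater than $L$. Assume that:
\begin{enumerate}
\item at every valuation, the maximal disc of $(C,J)$ contains at most $\mu$ points of $P$, and
\item for every $\eta>0$ there is $L$ such that $\chi_L:=\rho_{J\cup P_L}-\rho_J\preceq\eta\theta$ for large $N$.
\end{enumerate}
Let $R\subset C_Y$ be the set of ramification points over $P$. Then there is a thin set $R'$ such that the union $M$ of $R$, $R'$, and the preimage of $J$ satisfies
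\[
\rho_M+A\succeq c\,\theta
\]
along a subsequence.
\end{theorem}

\begin{proof}
In case (I) we have $P_L=P$, so the claim follows from (2) and $\rho_M\succeq\rho_J$. We assume that we are in case (II).

\step{1}{In this step, we attach a nef class to each vector.}

Since $J\neq\emptyset$, the fundamental group of $C\setminus(J\cup P)$ is free on a set containing one loop around each point of $P$. We lift the monodromy to $\hat G$, using the lifts in (b) for these loops. This gives a connected Galois cover $\hat C\to C$ whose group contains $\hat S$.

For $\Xi\subset V$, let $C_\Xi$ be the quotient of $\hat C$ by the pointwise stabilizer of $\Xi$. We mark it by its ramification points and its points over $J$. Let $\rho_\Xi$ be the resulting class, and put $\lambda_\Xi=\rho_\Xi+A$. We choose a smooth projective alteration $Z$ of $X$ whose generic point lifts to $\hat C$ and on which all these classes are defined. They are nef, and $\lambda_0=\rho_J+A$ and $\lambda_V=\theta$.

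Let $R'$ consist of the exceptional fixed points in (b). For $\sigma\in\oo$, the map $C_\sigma\to C_Y$ is \'etale over $C_Y\setminus M$, and no marked point lies over this set. So maximal discs lift, and $\rho_\sigma\preceq\rho_M$. It remains to prove that $\lambda_\sigma\succeq c\theta$.

Pulling back forms gives an effective divisor $\varphi_\Xi$ in the class $\lambda_\Xi-\lambda_0$. Fix a valuation $v$, and identify the maximal disc of $(C,J)$ with the unit disc centered at $z$. Let $I(r)$ be the stabilizer of the component through $z$ of the preimage in $\hat C$ of the open disc of radius $r$. The maximal disc of $C_\Xi$ maps isomorphically onto a subdisc. Therefore,
\[
\varphi_\Xi(v)=-\log\max\{r\leq1\mid I(r)\text{ fixes }\Xi\}.
\]
In the same way, $\chi_L$ is an effective divisor, which measures the distance from $z$ to $P_L$.

For $\sigma,\sigma'\in\oo$, put
\[
\tau=\sigma'-\sigma,\qquad \Xi=\{\sigma,\sigma'\},\qquad E=E_{\sigma,\sigma'}:=\varphi_\Xi-\varphi_\tau .
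\]
A group fixing two of $\sigma,\sigma',\tau$ fixes the third. So at every valuation, at least two of $\varphi_\sigma,\varphi_{\sigma'},\varphi_\tau$ agree with $\varphi_\Xi$. Hence, the effective divisors $E$, $\varphi_\Xi-\varphi_\sigma$, and $\varphi_\Xi-\varphi_{\sigma'}$ are pairwise disjoint. In particular, $E\leq\varphi_\sigma$, and
\begin{equation}\label{eq:agree}
\lambda_\sigma\equiv\lambda_{\sigma'}\equiv\lambda_\Xi\quad\text{on the support of }E.
\end{equation}

We have the following bounds for averages over $\oo$:
\begin{equation}\label{eq:avg}
\operatorname{avg}_\sigma\varphi_\sigma\geq c\,\varphi_V,\qquad
\operatorname{avg}_{\sigma'}E_{\sigma,\sigma'}\geq c(\mu L)\,(\varphi_\sigma-\chi_L).
\end{equation}
For the first, take an inertia element for a point of $P$ nearest to $z$. It moves some $\sigma\in\oo$. So it moves every point of $\sigma+V'$, where $V'$ is a hyperplane containing its fixed space but not $\sigma$. Now apply (a). For the second, take $r$ with $-\log r=\chi_L(v)$. By (1), the fixed space of $I(r)$ has codimension at most $\mu L$. If it contains $\tau$, then $\varphi_\tau(v)\leq\chi_L(v)$. Apply (a) again.

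\step{2}{In this step, we choose a polarization.}

We rescale intersection numbers so that $\theta^n=1$. The numbers $\lambda_\sigma^j\lambda_0^k\theta^{n-j-k}$ lie in $[0,1]$ and do not depend on $\sigma\in\oo$. We may assume that they converge. Let $f$ be maximal with $\lim\lambda_0^f\theta^{n-f}>0$. Let $\nu$ be maximal with $\lim\lambda_\sigma^\nu\lambda_0^f\theta^{n-f-\nu}>0$.

If $f+\nu=n$, then $\lambda_\sigma^n\geq c$. Siu's inequality~\cite[Theorem 2.2.15]{Laz04} gives $\lambda_\sigma\succeq(c/n)\theta$, and we are done. So we assume that $f+\nu<n$, and we look for a contradiction. By~\eqref{eq:avg}, we have $\nu\geq1$. Put $\Theta_\sigma=\lambda_\sigma^{\nu-1}\lambda_0^f\theta^{n-f-\nu-1}$. Then
\begin{equation}\label{eq:deg}
\lambda_\sigma\theta\,\Theta_\sigma\geq c,\qquad\lambda_\sigma^2\,\Theta_\sigma=o(1),\qquad\lambda_0\theta\,\Theta_\sigma=o(1).
\end{equation}

\step{3}{In this step, we estimate $E$ on the divisors adjacent to it.}

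Let $W$ be a prime divisor of $Z$ that meets the support of $E$ without being contained in it. By disjointness, $\varphi_\sigma,\varphi_{\sigma'},\varphi_\tau,\varphi_\Xi$ have the same order $-\log r$ along $W$. We claim that if $\varphi_\sigma(W)>\chi_L(W)$, then
\begin{equation}\label{eq:wall}
W\cdot E\,\Theta_\sigma\leq b(L)\,W\cdot(\lambda_\sigma\Theta_\sigma+\lambda_{\sigma'}\Theta_{\sigma'}).
\end{equation}

The closed disc of radius $r$ contains at most $\mu$ points of $P$ and none of $P_L$. So the monodromy over it has order bounded in terms of $L$. Let $x$ identify it with the closed unit disc, with $x(z)=0$. Let $\xi$ be one of $\sigma,\sigma',\tau,\Xi$. Add $z$ to the marking of $C_\xi$, and take the stable reduction along $W$. Let $\bar C_\xi$ be the component containing $z$, and let $\Sigma_\xi$ be the set of its other special points. Then $\rho_\xi|_W$ is the class $\psi_z$ of $(\bar C_\xi,\Sigma_\xi,z)$.

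The function $x$ reduces to a finite map $\bar C_\xi\to\pp^1$. A point lies outside $\Sigma_\xi$ exactly when the region reducing to it maps isomorphically onto a finite residue disc. So $\Sigma_\xi$ contains the poles and the critical points, and both its size and the degree of $x$ are bounded in terms of $L$. Put $\Lambda_\xi=x(\Sigma_\xi)\setminus\{0,\infty\}$. This set is nonempty. Otherwise $x$ would have degree one, as it is unramified at $z$, and the component would be unstable. The stabilizer of a region over a residue disc fixes $\tau$ if it fixes $\sigma$ and $\sigma'$. Thus,
\[
\Lambda_\tau\subset\Lambda_\sigma\cup\Lambda_{\sigma'}.
\]

Let $u$ be a divisorial valuation on an alteration of $W$. Let $r_\xi$ be the radius, measured by $x$, of the maximal disc of $(\bar C_\xi,\Sigma_\xi)$ around $z$ at $u$. The restriction of $\varphi_\Xi-\varphi_\xi$ to $W$ is the divisor of the natural map of cotangent lines at $z$. So its order at $u$ is $\log(r_\xi/r_\Xi)$. Moreover,
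\[
\min_{a\in\Lambda_\xi}|a|_u\leq r_\xi\leq\max_{a\in\Lambda_\xi}|a|_u .
\]
Indeed, over the open disc whose radius is the minimum, the component through $z$ is branched at most over $0$. It is unramified at $z$, so it has degree one. On the other hand, a section over a disc containing $\Lambda_\xi$ extends to $\pp^1$, and so it meets $\Sigma_\xi$.

If $E|_W$ has positive order at $u$, then $r_\sigma=r_{\sigma'}=r_\Xi$ by disjointness. The last two displays then show that this order is at most $\log|a/a'|_u$, for some $a,a'$ that lie both in $\Lambda_\sigma$ or both in $\Lambda_{\sigma'}$. Let $\Pi_\xi$ be the sum of the polar divisors of all the ratios of elements of $\Lambda_\xi$. On a smooth alteration of $W$, we get $E|_W\leq\Pi_\sigma+\Pi_{\sigma'}$. Write $E|_W=E_1+E_2$ with $0\leq E_1\leq\Pi_\sigma$ and $0\leq E_2\leq\Pi_{\sigma'}$. By~\eqref{eq:agree},
\[
E|_W\,\Theta_\sigma=E_1\Theta_\sigma+E_2\Theta_{\sigma'}\leq\Pi_\sigma\Theta_\sigma+\Pi_{\sigma'}\Theta_{\sigma'}.
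\]
Lemma~\ref{lem:height} gives $\Pi_\xi\preceq b(L)\lambda_\xi|_W$, and~\eqref{eq:wall} follows.

\step{4}{In this step, we prove that $E^2\Theta_\sigma\geq-o(1)$.}

Write $\varphi_\sigma=\varphi'+\varphi''$, where $\varphi'$ collects the components contained in the support of $E$. We omit the factor $\Theta_\sigma$. Since $E\equiv\lambda_\Xi-\lambda_\tau$ and $E\leq\varphi'$, equation~\eqref{eq:agree} gives
\[
-E^2\leq E\lambda_\tau\leq\varphi'\lambda_\tau=\varphi'\lambda_\sigma-\varphi_\sigma E+\varphi''E .
\]
We have $\varphi'\lambda_\sigma\leq\lambda_\sigma^2$ and $-\varphi_\sigma E\leq\lambda_0E\leq\lambda_0\theta$. Both are $o(1)$ by~\eqref{eq:deg}.

Fix $\eta>0$, and take $L$ as in (2). By~\eqref{eq:wall}, the components $W$ of $\varphi''$ with $\varphi_\sigma(W)>\chi_L(W)$ contribute at most
\[
b(L)\,(\varphi_\sigma\lambda_\sigma\Theta_\sigma+\varphi_{\sigma'}\lambda_{\sigma'}\Theta_{\sigma'})=o(1)
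\]
to $\varphi''E$. For the other components we use $WE\leq W\lambda_\Xi$. They contribute at most $\chi_L\lambda_\Xi\leq\eta$. Since $\eta$ is arbitrary, this finishes the step.

\step{5}{In this step, we apply the Hodge index theorem.}

By~\eqref{eq:deg} and (2), we can fix $L$ with $(\varphi_\sigma-\chi_L)\theta\,\Theta_\sigma\geq c$. By~\eqref{eq:avg}, for each $\sigma$ there are at least $c|\oo|$ vectors $\sigma'$ with $E\theta\,\Theta_\sigma\geq c$. We join such pairs by an edge. This relation is symmetric by~\eqref{eq:agree}, and it is $\hat S$-invariant. The graph has at most $1/c$ components, and $\hat S$ has no proper subgroup of bounded index. So the graph is connected, and its diameter is at most $3/c$.

For a nef class $\zeta\preceq\theta$, define
\[
\alpha_\sigma(\zeta)=\frac{\zeta\lambda_\sigma\Theta_\sigma}{\theta\lambda_\sigma\Theta_\sigma}.
\]
Consider an edge, and the intersection form given by $\Theta_\sigma$. The class
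\[
\frac{E}{\theta E\,\Theta_\sigma}-\frac{\lambda_\sigma}{\theta\lambda_\sigma\Theta_\sigma}
\]
is orthogonal to $\theta$. Its square is at least $-o(1)$, by Step 4 and because $E\lambda_\sigma\Theta_\sigma\leq\lambda_\sigma^2\Theta_\sigma$. The form is negative semidefinite on $\theta^\perp$. So the Cauchy--Schwarz inequality gives
\[
\alpha_\sigma(\zeta)=\frac{\zeta E\,\Theta_\sigma}{\theta E\,\Theta_\sigma}+o(1).
\]
By~\eqref{eq:agree}, the fraction is symmetric in $\sigma$ and $\sigma'$. Since the diameter is bounded, $\alpha_\sigma=\alpha_{\sigma'}+o(1)$ for all $\sigma,\sigma'\in\oo$. In particular,
\[
\alpha_\sigma(\lambda_{\sigma'})=\alpha_{\sigma'}(\lambda_{\sigma'})+o(1)=o(1).
\]
Averaging over $\sigma'$ and using~\eqref{eq:avg}, we get $1=\alpha_\sigma(\theta)=o(1)$. This is the desired contradiction.
\end{proof}

\section{Proof of the main theorems}

\subsection{Covers of a fixed variety}
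In this subsection, we prove Theorem~\ref{thm:fixed}.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
We argue by induction on $n=\dim U$. Suppose that there is a sequence of counterexamples with $N\to\infty$. We may assume that Proposition~\ref{prop:groups} applies to it. We are free to shrink $U$.

\step{1}{In this step, we define a limit group.}

By a diagonal argument, we may assume that the length of the monodromy of each element of $\pi_1(U)$ is either eventually bounded or tends to infinity. The elements of the first kind form a normal subgroup. Let $\Gamma$ be the quotient. A finitely generated subgroup with finite image in $\Gamma$ has images of bounded order in the groups $G$.

Apply Theorem~\ref{thm:shaf}, and shrink so that $U\to U_1$ is a topological fibration. The monodromy along a fiber is a normal subgroup of $G$ of bounded order, so it is trivial. Hence, the covers are pulled back from $U_1$. If $\dim U_1<n$, we conclude by induction. So we may assume the following:
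\begin{itemize}
\item[($*$)] The fundamental group of the normalization of any positive-dimensional subvariety through a very general point has infinite image in $\Gamma$.
\end{itemize}
We will show that the covers are then of general type.

\step{2}{In this step, we construct a log canonical pair.}

For a divisorial valuation $v$, let $e(v)\leq\infty$ be the order in $\Gamma$ of a loop $\gamma_v$ around $v$. Given a compactification $X$ of $U$, put $\Delta=\sum(1-1/e(v))v$, summed over the boundary divisors. We claim that there is a projective, $\mathbb Q$-factorial, toroidal $X$ such that, for every $v$:
\begin{enumerate}
\item[(i)] $e(v)=\infty$ if and only if the center of $v$ lies in $\lfloor\Delta\rfloor$, and
\item[(ii)] the log discrepancy of $(X,\Delta)$ at $v$ is at least $1/e(v)$.
\end{enumerate}

Start with a log smooth compactification. Each integral point of its cone complex determines a loop, additively on each cone. The loop $\gamma_v$ is conjugate to the loop of the point $\bar v$ given by the orders of the boundary components at $v$. In each cone, the points of finite order are cut out by a rational subspace. After a smooth subdivision, they form a face of each cone. This gives (i).

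Let $a$ be the piecewise linear function with value $1/e$ on the generators of the rays. The log discrepancy at $v$ is at least $a(\bar v)$, and it is at least one if $\bar v=0$. So (ii) holds if $a\geq1$ at all the nonzero integral points whose loop is trivial in $\Gamma$. Only finitely many such points have $a<1$. A star subdivision at one of them keeps (i), does not decrease $a$, and raises $a$ to at least one at that point. Repeating this proves the claim.

We write $Q=K_X+\Delta$, and we fix an ample divisor $H$ on $X$.

\step{3}{In this step, we compare $Q$ with the canonical class of the cover.}

Fix a log resolution $(X_1,D_1)$ of $X$ and its boundary. Let $Y$ be a toroidal resolution of the normalization of $X_1$ in the cover. Let $w$ be a boundary divisor of $Y$, lying over a valuation $v$ with ramification index $e_w$. Define $\Delta_Y$ by giving $w$ the coefficient
\[
1-\frac{e_w}{\operatorname{lcm}(e_w,e(v))}.
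\]
We claim that
\begin{equation}\label{eq:QY}
Q\preceq K_Y+\Delta_Y\qquad\text{and}\qquad\Delta_Y\preceq o(1)H .
\end{equation}
The first inequality follows from (ii) and the ramification formula.

For the second, fix a number $t$. The components with $e_w\,v(D_1)>t$ add up to at most the pull-back of $D_1/t$. The others have $e_w\leq t$, and they lie over a fixed finite set of toroidal valuations. If such a component has nonzero coefficient, then $\gamma_v^{e_w}$ is nontrivial in $\Gamma$ and fixes the sheets that belong to $w$. By~\eqref{eq:fpr}, this involves $o(N)$ sheets. Take a fixed fibration by general complete intersection curves on a model that extracts these valuations. By Lemma~\ref{lem:thin}, these components add up to $\preceq o(1)H$. Letting $t$ grow proves the claim.

It is now enough to show that
\begin{equation}\label{eq:goal}
K_Y+\Delta_Y\succeq cH.
\end{equation}
This is clear if $Q$ is big. From now on, we assume that it is not.

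\step{4}{In this step, we find a fibration with nilpotent monodromy.}

By Theorem~\ref{thm:mmp}, a birational model of $(X,\Delta)$ has a fibration onto a projective variety $T$, with $\dim T<n$ and log canonical general fiber $(F,\Delta_F)$. Either $-(K_F+\Delta_F)$ is ample, or
\begin{equation}\label{eq:CY}
K_F+\Delta_F\sim_{\mathbb Q}0\quad\text{and}\quad Q\succeq A_T\text{ for an ample class $A_T$ on }T.
\end{equation}
We choose $X_1$ so that it maps to $T$.

The image in $\Gamma$ of the fundamental group of a general fiber of $U\to T$ is a quotient of the orbifold fundamental group of $(F,\Delta_F)$. By Theorem~\ref{thm:nil}, it has a torsion-free nilpotent normal subgroup $\Gamma'$ of finite index. This subgroup defines a Galois cover of the general fiber. After a finite base change $T'\to T$, it spreads out to a smooth projective variety $X'$ over $X_1\times_TT'$. Over a valuation $v$ dominating $T$ with $e(v)<\infty$, its ramification index is exactly $e(v)$.

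Let $U'\subset X'$ be the part lying over $X\setminus\lfloor\Delta\rfloor$ and over a small open subset of $T'$. We may assume that its complement $\partial$ is a simple normal crossing divisor. Let $F'$ be a very general fiber of $U'\to T'$. By (i), the loops around divisors of $F'$ have finite order in $\Gamma'$, so they are trivial. Hence, we have a homomorphism $\pi_1(F')\to\Gamma'$.

\step{5}{In this step, we construct logarithmic forms.}

Let $\mathrm{alb}\colon F'\to\mathcal G$ be the quasi-Albanese map. After enlarging $T'$, it is defined in the family. Let $\Phi$ be a smooth variety with a nonconstant map to $F'$ that passes through a very general point and is contracted by $\mathrm{alb}$. We claim that $\Phi$ has a nonconstant unit.

By ($*$), the map from the Malcev Lie algebra of $\Phi$ to that of $F'$ is nonzero. It vanishes on $H_1$. So it induces a nonzero map from $H_1(\Phi,\mathbb Q)$ to the $k$-th lower central quotient of the target, for some $k\geq2$. This is a morphism of mixed Hodge structures~\cite{Hai87}, and its target has weights at most $-2$. Therefore, $H^1(\Phi,\mathbb Q)$ contains a copy of $\mathbb Q(-1)$. Such a copy is spanned by the logarithmic differential of a unit, which proves the claim.

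Let $K_0$ be the algebraic closure in $\mathbb C(X')$ of the function field of the image of the relative quasi-Albanese map. Let $\omega_0$ be a nonzero top form of $K_0$, obtained as a wedge of invariant forms on $\mathcal G$ and a top form on $T'$. Suppose that $K_j$ and $\omega_j$ are defined, and that $K_j$ has transcendence degree less than $n$. By the claim, the geometric generic fiber over $K_j$ of a resolved model of $U'$ has a nonconstant unit $x$. It is defined over a finite extension of $K_j$, which we adjoin to the ambient field. We let $K_{j+1}$ be the algebraic closure of $K_j(x)$ in this field, and we put $\omega_{j+1}=\omega_j\wedge\dlog x$.

Let $\tilde X$ be the normalization of $X'$ in the resulting field. We check by induction that each $\omega_j$ is a regular section of the pull-back of $\Omega^\bullet_{X'}(\log\partial)$ at every divisor $w$ of $\tilde X$ that dominates $T'$. This is clear if $w$ lies over $\partial$. Otherwise, there are two cases.
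\begin{itemize}
\item Suppose that $w$ is trivial on $K_j$. Then the extensions made so far are unramified at $w$, and $x$ is a unit at $w$. So $\omega_{j+1}$ is regular.
\item Suppose that $w$ is nontrivial on $K_j$. Then the top form $\omega_j$ is a multiple of a logarithmic form with nonzero residue along $w$. Being regular, it equals $s$ times a logarithmic form, where $s$ is a local equation of the divisor of $X'$ below $w$. The same holds for $\omega_{j+1}$, which is therefore regular.
\end{itemize}

Let $\omega$ be the last form, of degree $n$. Its norm gives a nonzero section of a multiple of $K_F+\Delta_F$. So we are in the case~\eqref{eq:CY}. Taking norms also shows that $F'$ has logarithmic Kodaira dimension zero.

\step{6}{In this step, we construct a family of curves by translation.}

We define a smooth affine hyperbolic curve $C_0$ over $\mathbb C(T')$, and a curve fibration on $\tilde X\times_{T'}C_0$, as follows.
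\begin{itemize}
\item Suppose that $\mathrm{alb}$ is generically finite. Then it is dominant, by~\cite[Theorem 28]{Kaw81}. Choose $C_0$ with a nonconstant map $\iota\colon C_0\to\mathcal G$. The fibration is given by $\mathrm{alb}-\iota$, and we let $\omega_B$ be the pull-back of $\omega$ by this map.
\item Otherwise, $\omega=\omega_j\wedge\dlog x$. Let $C_0=\pp^1\setminus\{0,1,\infty\}$, with coordinate $\iota$. The fibration is given by the field $K_j(x/\iota)$, and we let $\omega_B=\omega_j\wedge\dlog(x/\iota)$.
\end{itemize}
In both cases, we take the Stein factorization and call its base $B$. The generic fiber $C$ maps nontrivially to $C_0$ and to $X$.

Let $T''$ be a projective model of $C_0$ over $T'$, and let $A$ be an ample divisor on it. Let $\mathcal U$ be the part of $U'\times_{T'}C_0$ over a small open subset of $T''$. By Step 5, the form $\omega_B$ and the top form $\omega\wedge d\beta$, for a nonconstant function $\beta$ on $C_0$, are regular logarithmic forms for $\mathcal U$ in the sense of Lemma~\ref{lem:forms}, after a twist by a fixed multiple of $A$.

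Let $J$ be the set of points of $C$ that do not lie over $\mathcal U$. It is a nonempty marking, since $C\setminus J$ maps to $C_0$. Let $P$ be the set of the remaining branch points of the induced cover $C_Y\to C$. We may assume that $P$ does not depend on the index. The loops around $P$ are trivial in $\pi_1(F')$, so their monodromy has bounded length.

The monodromy group of the total space has bounded index in $G$, so it contains $S$. The monodromy group of $C$ is normal in it, and it is nontrivial by ($*$). Hence, it contains $S$ as well.

We claim that $\rho_{J\cup P}\succeq cH$. Let $\Phi$ be a component of a very general fiber of the moduli map of $(C,J\cup P,z)$. Over a finite cover of an open subset of $\Phi$, the family of pointed curves is a product. After shrinking again, the cover is \'etale over the product of this base with $C\setminus(J\cup P)$. So the monodromy along the base centralizes $S$, and it is trivial. By ($*$), the image of $\Phi$ in $X$ is a point. Thus, $H$ is a class on the image of the moduli map. Since $\psi_z$ is big on that image, the claim follows. In particular, $\theta=\rho_{J\cup P}+A$ is big.

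\step{7}{In this step, we prove~\eqref{eq:goal}.}

Let $\mathcal Y$ be a smooth projective model of $Y\times_X\mathcal U$, on which the complement $\partial$ of the preimage of $\mathcal U$ is a simple normal crossing divisor. The hypotheses of Theorem~\ref{thm:sheets} hold in dimension $n+1$, since $P$ is fixed and $P_L=\emptyset$ for large $L$. Lemma~\ref{lem:forms} also applies, because the extensions of Step 5 ramify only along divisors that do not dominate $B$. Taking traces on $\mathcal Y$, we get
\[
c\,\theta\preceq\rho_M+A\preceq K_{\mathcal Y}+\partial+bA+R+R' .
\]
The top form $\omega\wedge d\beta$ vanishes along $R$, so $R\preceq K_{\mathcal Y}+\partial+bA$. Since $R'$ is thin, $R'\preceq o(1)\theta$. Therefore,
\begin{equation}\label{eq:up}
cH\preceq K_{\mathcal Y}+\partial+bA .
\end{equation}

We may assume that $\beta$ induces a generically finite morphism $\mathcal Y\to Y\times\pp^1$. Consider the part of $Y\times\pp^1$ over a fixed small open subset of $T\times\pp^1$. There, every boundary divisor $w$ of $Y$ dominates $T$. In codimension one, the morphism is branched only along the divisors $w\times\pp^1$, and $\partial$ lies over those with $e(v)=\infty$. If $e(v)<\infty$, the ramification index is $\operatorname{lcm}(e_w,e(v))/e_w$, by Abhyankar's lemma. So the trace of $K_{\mathcal Y}+\partial$ is at most $K_{Y\times\pp^1}+\Delta_Y$ plus a fixed divisor from $T\times\pp^1$.

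We take the trace of~\eqref{eq:up} and restrict it to a very general fiber over $\pp^1$. This gives $cH\preceq K_Y+\Delta_Y+bA_T$. By~\eqref{eq:CY} and~\eqref{eq:QY}, we have $A_T\preceq K_Y+\Delta_Y$. This proves~\eqref{eq:goal}. So $K_Y$ is big for large $N$, which is a contradiction.
\end{proof}

\subsection{Covers of projective space}
In this subsection, we prove Theorem~\ref{thm:main}. We first bound the contact of lines with the branch hypersurface.

\begin{lemma}\label{lem:contact}
Let $D\subset\pp^n$ be a hypersurface with multiplicities at most $\mu$. Every line through a general point of $\pp^n$ meets $D$ with multiplicity at most $n\mu$ at each point.
\end{lemma}

\begin{proof}
Otherwise, there is a dominant family $(t,s)\mapsto a(t)+s\,a'(t)$ of lines in an affine chart, with $n-1$ parameters $t$, on which the equation of $D$ vanishes to order greater than $n\mu$ along $s=0$. The Jacobian has degree at most $n-1$ in $s$. So each partial derivative on the chart lowers the order along $s=0$ by at most $n$. Then all the derivatives of order at most $\mu$ vanish at $a(t)$, which is a contradiction.
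\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of such covers with $N\to\infty$. We may assume that $Y$ is smooth and projective and that it maps to $\pp^n$. Let $D$ be the branch hypersurface, of degree $\delta$.

First, suppose that $\delta$ is bounded. We may assume that all the $D$ belong to one family over a smooth connected base, with a simultaneous log resolution. Fix a member $D_0$. Each cover has no nontrivial automorphisms, so it extends to the family after a finite \'etale base change. The extension has a simultaneous toroidal resolution. Rational connectedness is invariant under smooth deformations~\cite{KMM92}. So $\pp^n\setminus D_0$ has rationally connected \'etale covers of Lie type of unbounded degree. This contradicts Theorem~\ref{thm:fixed}.

Now, suppose that $\delta\to\infty$. Let $X\to B=\pp^{n-1}$ be the $\pp^1$-bundle given by projection from a general point, and let $H$ be the hyperplane class of $\pp^n$. Then $-2H\preceq K_{X/B}\preceq0$. The generic fiber has monodromy group $G$. Let $P$ be cut out by $D$, and let $J$ be cut out by $n+2$ general hyperplanes.

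On every fiber, $J$ has at least two distinct points. So each maximal disc of $(C,J)$ lies in a residue disc, and it contains at most $n\mu$ points of $P$ by Lemma~\ref{lem:contact}. For a divisor $D'\leq D$ cutting out $P'\subset P$, the order of $\rho_{J\cup P'}-K_{X/B}$ at a valuation is
\[
\max_{j\in J\cup P'}\bigl(-\log\operatorname{dist}(z,j)\bigr),
\]
where $\operatorname{dist}$ is the chordal distance. The order of $D'$ is the sum of the same terms over $P'$, and at most $n\mu$ of them are nonzero. Hence,
\begin{equation}\label{eq:lines}
\Bigl(\frac{\deg D'}{n\mu}-2\Bigr)H\preceq\rho_{J\cup P'}\preceq(\deg D'+n+2)H,
\qquad \rho_{J\cup P'}-\rho_J\preceq D'.
\end{equation}

We claim that there is a thin set $R'$ such that, in the notation of Theorem~\ref{thm:sheets}, we have $\rho_M\succeq c\delta H$. Let $D_L\leq D$ correspond to $P_L$. Suppose that $\limsup(\deg D_L)/\delta$ tends to zero as $L\to\infty$. Then Theorem~\ref{thm:sheets} applies with $A=0$, by~\eqref{eq:lines}, and the claim follows. Otherwise, along a subsequence we can let $L\to\infty$ with $\deg D_L\geq c\delta$. Let $R'$ be the set of unramified points over $P_L$. It is thin by~\eqref{eq:fpr}, and $\rho_M\succeq\rho_{J\cup P_L}\succeq c\delta H$. This proves the claim.

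We apply Lemma~\ref{lem:forms} with $\partial=0$ and the twist $nH$:
\[
c\delta H\preceq K_Y+nH+(n+2)H+R+R'.
\]
The ramification formula gives $R\preceq K_Y+(n+1)H$. Lemma~\ref{lem:thin} and~\eqref{eq:lines} give $R'\preceq o(\delta)H$. So $K_Y$ is big for large $\delta$, and $Y$ is not rationally connected.
\end{proof}

\section{Applications}

In this section, we prove the two corollaries. First, we show that Theorem~\ref{thm:main} cannot be stated for composition factors.

\begin{example}\label{ex}
Let $X\to\pp^1$ be a rational elliptic surface with a section and nonconstant $j$-invariant. Let $U$ be the union of its smooth fibers. Multiplication by a prime $p$ is a finite \'etale map $U\to U$. For large $p$, its monodromy group is $\ff_p^2\rtimes{\rm SL}_2(\ff_p)$. A birational map $X\dashrightarrow\pp^2$ turns these maps into rational self-maps of $\pp^2$ branched inside one fixed curve. So ${\rm PSL}_2(\ff_p)$ occurs as a composition factor for all large $p$, with bounded multiplicities.
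\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:self}]
By the classification of finite simple groups, we may assume that the monodromy group $S$ is of Lie type. A maximal subgroup containing a point stabilizer defines an intermediate cover of Lie type, with the same Galois closure and the same branch hypersurface. This cover is unirational. By Theorem~\ref{thm:main}, we get $|S|\leq N(n,\mu)!$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Let $Z\to U$ be the torsor. A point with reducible fiber lifts to a $k$-point of $Z/S'$ for one of the finitely many maximal subgroups $S'<S$. If $|S|>N(U_{\mathbb C})!$, then Theorem~\ref{thm:fixed} applies to each $Z/S'$. By specialization, each of them dominates a positive-dimensional variety of general type over a finite extension of $k$. By the Bombieri--Lang conjecture, their $k$-points are not Zariski dense.
\end{proof}

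\end{document}
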